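\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Scl}{{\mathcal S}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem*{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\title{Resolvents of Finite Reflection Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{12F10 (Galois theory), 12J20 (Valuation theory),
13A50 (Invariant theory), 51F15 (Reflection groups).}

\begin{document}

\begin{abstract}
Klein's resolvent problem asks how many parameters an equation still needs
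once radicals may be used freely. We solve it for the reflection groups
$\GL_n(q)$, $q\geq 4$, in their own characteristic: all $n-1$ parameters are
needed. More strongly, every formula for a solution contains a chain of nested
algebraic functions whose numbers of variables add up to at least $n-1$. We
deduce the same sharp bound over $\C$, in every dimension, for explicit sparse
polynomials and for certain congruence covers of ball quotients. We also show
that, for a set of characteristics of positive density, radicals reduce the
general sextic and septic further than Hilbert's conjectures allow.
\end{abstract}
\maketitle

\section{Introduction}
In 1786, E. Bring used radicals to remove all but one parameter from the
quintic. In 1836, W. R. Hamilton left two in the sextic and three in the
septic. F. Klein recast such reductions in terms of {\em form problems}: given
the invariants of a point under a finite linear group, find the point. The form
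problems of two reflection groups, the icosahedral group and the Valentiner
group, govern the quintic and the sextic. They were later attacked by iterating
equivariant maps on $\PP^1$ and $\PP^2$ \cite{DM,CD}, and A. Shepler developed
her theory of semiinvariant forms \cite{Sh} to describe such maps.

Behind this work lies the question of whether the number of parameters can be
lowered any further. When radicals are free and one other algebraic function is
allowed, this is a form of Klein's resolvent problem. When functions may be
nested at will, it is the algebraic form of Hilbert's thirteenth problem, and
the least number of variables is called the {\em resolvent degree}
\cite{Hi,Br75,AS}. Upper bounds keep improving: Z. Reichstein and F. Scavia
\cite{RS} have just reached $n-2-\lfloor\sqrt{n-2}\rfloor$ for the resolvent
degree of the general polynomial of degree $n$. Lower bounds are known when no
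auxiliary irrationalities are allowed \cite{BR}, or only those of degree prime
to a given prime \cite{FKW1}. Radicals destroy the obstructions used there, and
we know of no published lower bound greater than $1$ that allows all radicals
(see \cite{FKW2} for the problem).

We prove here a lower bound that allows all radicals, takes nesting into
account, and is sharp in every dimension. Give each formula a {\em weight} as
follows. The coefficients of the equation and the constants have weight $0$.
Arithmetic operations and radicals do not raise the weight. Applying an
algebraic function of $d$ variables adds $d$ to the largest weight of its
arguments.

\begin{thm}
Let $q\geq 4$ be a power of a prime $p$, let $n\geq 2$, and put
$[j]=(q^j-1)/(q-1)$. Over an algebraically closed field of characteristic $0$
or $p$, every formula for a root of
\begin{equation}\label{poly}\tag{$*$}
   f(y)=y^{[n]}+a_{n-1}\,y^{[n-1]}+\cdots+a_2\,y^{[2]}+a_1\,y+1
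\end{equation}
in terms of the variables $a_1,\ldots,a_{n-1}$ has weight at least $n-1$.
\end{thm}

The root is itself a function of $n-1$ variables, so the bound is attained. In
particular, no Tschirnhaus transformation by radicals removes even one
parameter from (\ref{poly}), and functions of $d$ variables must be nested at
least $(n-1)/d$ deep. For instance, the complex equation
$$
   y^{85}+a\,y^{21}+b\,y^5+c\,y+1=0
$$
cannot be solved by radicals and any number of algebraic functions of two
variables, unless one of these functions occurs inside another. The theorem
remains true if we also solve, at no cost, every auxiliary equation whose Galois
group has no subquotient $\PSL_2(q)$. It does not settle Hilbert's problem,
since it leaves room for long chains of functions of few variables.

In characteristic $p$, equation (\ref{poly}) is the form problem of the
reflection group $\GL_n(q)$ \cite{Di}; it is one of S. Abhyankar's projective
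polynomials \cite{Ab}. The proof uses a feature that complex reflection groups
lack. Over $\C$, the reflections about a hyperplane form a cyclic group which is
central in the stabilizer of the hyperplane, and a radical removes the
ramification that they cause. In $\GL_n(q)$, the transvections about a
hyperplane are permuted by $\GL_{n-1}(q)$, and their ramification cannot be
removed until the form problem of $\GL_{n-1}(q)$ has been solved. We also apply
this idea to the Weyl group of type $E_6$ and to congruence covers. In the
opposite direction, we show that radicals reduce the sextic to one parameter in
a quarter of all prime characteristics, and the septic to two parameters in half
of them.

Our arguments owe much to earlier work. Inertia groups have been used to bound
the number of parameters since J. Buhler and Reichstein \cite{BR}, and
A. Khovanskii used local monodromy against formulas without division \cite{Kh}.
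Passing from characteristic $0$ to characteristic $p$ follows \cite{BRV,Re}, and
our filtration refines the closures of \cite{Re}. B. Farb, M. Kisin and
J. Wolfson brought reduction modulo $p$ to bear on congruence covers
\cite{FKW1} and formalized classes of auxiliary irrationalities \cite{FKW2}.
O. Edens and Reichstein \cite{ER} found the first characteristics in which
Hilbert's conjectures fail.

\section{Notation}
Let $k$ be an algebraically closed field. Let $K\supset k$ be a field with
algebraic closure $\Omega$. For a subfield $F\subset\Omega$, let $\overline F$
be its algebraic closure in $\Omega$. For $K\subset E\subset\Omega$, let
$\Gamma_E:=\Aut(\Omega/E)$. In characteristic $p$, we count $p$-th roots and
roots of $X^p-X-a$ as radicals.

Fix a class $\Scl$ of finite groups that contains the cyclic groups and is
closed under subgroups, quotients and extensions. The smallest choice is the
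class of solvable groups. Another is the class of groups that do not have a
given nonabelian simple group as a subquotient. For a profinite group $\Gamma$,
let $\Gamma^\sharp$ be the intersection of the open normal subgroups with
quotient in $\Scl$. The closure properties of $\Scl$ give
$$
   (\Gamma^\sharp)^\sharp=\Gamma^\sharp,\qquad
   \phi(\Gamma^\sharp)=\phi(\Gamma)^\sharp,\qquad
   \Gamma_1^\sharp\subset\Gamma^\sharp
$$
for continuous homomorphisms $\phi$ and closed subgroups
$\Gamma_1\subset\Gamma$. In particular, every continuous homomorphism from
$\Gamma^\sharp$ to a prosolvable group is trivial. Let $E^\sharp\subset\Omega$
be the fixed field of $\Gamma_E^\sharp$. It is perfect and closed under
radicals, and $(E^\sharp)^\sharp=E^\sharp$.

Define fields $K_0\subset K_1\subset\cdots\subset\Omega$ by
$$
   K_0:=K^\sharp,\qquad
   K_w:=\Bigl(K_{w-1}\cdot\prod_F\overline F\Bigr)^{\sharp},
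$$
where the compositum runs over all fields $F$ such that
$$
   k\subset F\subset K_{w-d}\quad\text{and}\quad \trdeg_kF\leq d
   \qquad\text{for some } 1\leq d\leq w .
$$
By induction, the value of any formula of weight at most $w$ in elements of $K$
lies in $K_w$. Each $K_w$ is normal over $K$. We have $(K_0)_w=K_w$, and
$K\subset K'$ implies $K_w\subset K'_w$. Define the {\em weight} of a finite
extension $L/K$ as
$$
   w(L/K):=\min\{w: L\subset K_w\}.
$$

We recall some facts about Krull valuations (see \cite{En,EP}). Let $v$ be a
valuation of $\Omega$, and write $\wt E$ for the residue field of a subfield
$E$. The field $\wt k$ is algebraically closed, and the residue field of
$\overline F$ is an algebraic closure of $\wt F$. If $F\supset k$ has finite
transcendence degree, then
$$
   \trdeg_{\wt k}\wt F\leq\trdeg_kF,
$$
and the inequality is strict if $v$ is trivial on $k$ but not on $F$. The
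{\em decomposition group} $D\subset\Gamma_K$ is the stabilizer of the valuation
ring. It maps onto $\Gamma_{\wt K}=\Aut(\wt\Omega/\wt K)$. The kernel $I$ is the
{\em inertia group}, and it is prosolvable. The images of $D$ and $I$ in the
group of a Galois extension $L/K$ are the decomposition and inertia groups of
that extension. We write $\wt K_w$ for the $w$-th field attached to $\wt K$,
with $\wt k$ as ground field.

\section{Specialization}

The next lemma will be used to show that passing to residue fields cannot raise
the weight.

\begin{lemma}\label{lemma:delta}
Let $v$ be a valuation of $\Omega$. Let $D_w\subset D$ be the preimage of
$\Gamma_{\wt K_w}$, and let $\Delta_w:=D_w^\sharp$. Then $\Delta_w$ is normal in
$D$, and
\begin{enumerate}
\item[(a)] every field fixed pointwise by $\Delta_w$ has residue field
contained in $\wt K_w$;
\item[(b)] if $\Delta_w$ fixes a field $F$ pointwise and the algebraic closure
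of $\wt F$ lies in $\wt K_w$, then $\Delta_w$ fixes $\overline F$ pointwise;
\item[(c)] $\Delta_w$ fixes $K_w$ pointwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\wt K_w$ is normal over $\wt K$, the groups $D_w$ and $\Delta_w$ are
normal in $D$. The image of $\Delta_w$ in $\Gamma_{\wt K}$ is
$\Gamma_{\wt K_w}^\sharp$, whose fixed field is $\wt K_w$. This gives (a). In
(b), $\Delta_w$ acts on $\overline F$ through the inertia group of
$\overline F/F$. That group is prosolvable, so the action is trivial.

We prove (c) by induction. For $w=0$, it holds because
$\Delta_0\subset\Gamma_K^\sharp$. Let $w\geq1$. Then
$\Delta_w\subset\Delta_{w-1}$ fixes $K_{w-1}$. Suppose that
$k\subset F\subset K_{w-d}$ and $\trdeg_kF\leq d$, with $1\leq d\leq w$. By
induction and (a), $\wt F\subset\wt K_{w-d}$. Since
$\trdeg_{\wt k}\wt F\leq d$, the algebraic closure of $\wt F$ lies in
$\wt K_w$. By (b), $\Delta_w$ fixes $\overline F$. Thus $\Delta_w$ fixes the
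compositum $E'$ of $K_{w-1}$ and all these $\overline F$. Hence
$\Delta_w=\Delta_w^\sharp\subset\Gamma_{E'}^\sharp$, and $\Delta_w$ fixes
$K_w$.
\end{proof}

Every valuation of a finite extension of $K$ extends to $\Omega$, so (a) and
(c) imply

\begin{cor}\label{cor:special}
For every finite extension $L/K$ and every valuation of $L$,
$$ w(\wt L/\wt K)\leq w(L/K). $$
\end{cor}

Call a finite group $G$ {\em admissible} if it has a nonabelian simple normal
subgroup $T\notin\Scl$ with trivial centralizer. If a subgroup $N\subset G$ is
normalized by $T$, then $[N,T]\subset N\cap T$. Hence either $N=1$ or
$N\supset T$.

Our main tool is a condition under which the weight must drop.

\begin{prop}\label{prop:drop}
Let $L/K$ be a Galois extension with admissible group $G$. Let $v$ be a
valuation of $L$ that is trivial on $k$, with decomposition group $P$ and
inertia group $J$. If the centralizer of $J$ in $P$ is solvable, then
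$$ w(L/K)\geq w(\wt L/\wt K)+1. $$
\end{prop}

\begin{proof}
Let $\rho:\Gamma_K\to G$ be the restriction map, and let $w=w(L/K)$. Since
$\rho(\Gamma_K^\sharp)=G^\sharp\supset T^\sharp=T$, we have $w\geq1$. Let
$E=K_{w-1}$. The group $\rho(\Gamma_E)$ is normal in $G$ and nontrivial, so it
contains $T$.

We first show that $L\subset E\overline F$ for a single one of the fields $F$
in the definition of $K_w$. Each $\Gamma_{E\overline F}$ is normal in
$\Gamma_E$, so its image under $\rho$ is trivial or contains $T$. Suppose that
every one of these images contains $T$. If $A$ and $B$ are normal subgroups of
$\Gamma_E$ whose images contain $T$, then
$$ \rho(A\cap B)\supset[\rho(A),\rho(B)]\supset T. $$
By compactness, the image of the intersection of all the
$\Gamma_{E\overline F}$ contains $T$. Applying $\sharp$ gives
$\rho(\Gamma_{K_w})\supset T$, which contradicts $L\subset K_w$. So some
$\Gamma_{E\overline F}$ has trivial image. As $E\overline F$ is perfect, we
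have
$$
   L\subset E\overline F,\qquad k\subset F\subset K_{w-d},\qquad
   \trdeg_kF\leq d,\qquad 1\leq d\leq w .
$$

Extend $v$ to $\Omega$, and let $\Delta=\Delta_{w-1}$. By
Lemma~\ref{lemma:delta}(c), $\Delta$ fixes $E$, and hence $F$. By
Lemma~\ref{lemma:delta}(a), it suffices to show that $\Delta$ fixes $L$.

Suppose that $v$ is nontrivial on $F$. Then $\trdeg_k\wt F\leq d-1$, and
$$ \wt F\subset\wt K_{w-d}=\wt K_{(w-1)-(d-1)} $$
by Lemma~\ref{lemma:delta}. Hence the algebraic closure of $\wt F$ lies in
$\wt K_{w-1}$; if $d=1$, it is just $k$. By Lemma~\ref{lemma:delta}(b),
$\Delta$ fixes $\overline F$, and thus fixes $L$.

Suppose instead that $v$ is trivial on $F$. Then $\overline F$ maps injectively
to its residue field. An element of $\Delta\cap I$ preserves $\overline F$ and
acts trivially on residues, so it fixes $\overline F$, and thus fixes $L$. Both
$\Delta$ and $I$ are normal in $D$, so
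$$ [\rho(\Delta),J]=\rho([\Delta,I])\subset\rho(\Delta\cap I)=1. $$
Therefore $\rho(\Delta)$ lies in the centralizer of $J$ in $P$, and is
solvable. Since $\Delta=\Delta^\sharp$, it is trivial. Again $\Delta$ fixes
$L$.
\end{proof}

Let $G$ be any finite group and $U$ a faithful $G$-module of finite dimension
over $k$. Write $k(U)$ for the fraction field of the symmetric algebra of $U$.
The {\em form problem} of $G$ on $U$ is the extension $k(U)/k(U)^G$. The
following is the usual versality argument.

\begin{lemma}\label{lemma:generic}
If $L/K$ is Galois with group $H\subset G$, then
$$ w(L/K)\leq w\bigl(k(U)/k(U)^G\bigr). $$
\end{lemma}

\begin{proof}
Let $H$ act diagonally on $L(U)$. By Hilbert's Theorem 90, $L\otimes_kU$ has an
$L$-basis $y_1,\ldots,y_s$ of invariants. So $L(U)=L(y_1,\ldots,y_s)$ has fixed
field $K'=K(y_1,\ldots,y_s)$, which contains $k(U)^G$. Since $H$ acts faithfully
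on $k(U)$, we have $L(U)=K'\cdot k(U)$. Hence
$w(L(U)/K')\leq w(k(U)/k(U)^G)$. The lexicographic valuation in the $y_i$,
trivial on $L$, has residue field $L$ on $L(U)$ and residue field $K$ on $K'$.
Apply Corollary~\ref{cor:special}.
\end{proof}

So the weight of the form problem does not depend on $U$. We denote it by
$w_k(G)$. Note that $w_k(H)\leq w_k(G)$ for $H\subset G$.

\section{The criterion applied}

Let $k$ have characteristic $p$, and let $q$ be a power of $p$. The group
$\GL_n(q)$ acts on the $\F_q$-span $U_n$ of variables $x_1,\ldots,x_n$, and
hence on $k(x_1,\ldots,x_n)$. Let $A_n$ be its fixed field, and let $B_n$ be
the fixed field of the scalar matrices. Then $B_n/A_n$ is Galois with group
$\PGL_n(q)$.

\begin{prop}\label{prop:GL}
If $q\geq4$ and $\PSL_2(q)\notin\Scl$, then $w(B_n/A_n)\geq n-1$ for all
$n\geq2$.
\end{prop}

\begin{proof}
The simple group $\PSL_n(q)$ has $\PSL_2(q)$ as a subquotient, and it has
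trivial centralizer in $\PGL_n(q)$. So $\PGL_n(q)$ is admissible. In
particular $\PGL_2(q)^\sharp\neq1$, which settles the case $n=2$.

Let $n\geq3$, and consider the valuation $v=-\deg_{x_n}$ of
$k(x_1,\ldots,x_n)$. Its residue field is $k(x_1,\ldots,x_{n-1})$. The
stabilizer of the hyperplane $U_{n-1}\subset U_n$ preserves $v$, and it acts on
the residue field through all of $\GL_{n-1}(q)$. Since $B_{n-1}\subset B_n$, it
follows that
$$ \wt B_n=B_{n-1}\qquad\text{and}\qquad \wt A_n\subset A_{n-1}. $$

We compute the decomposition group $P$ of $v$ in $B_n/A_n$. For nonzero
$u\in U_n$, the element $u^{q-1}\in B_n$ is a unit for $v$ exactly when
$u\in U_{n-1}$. So $P$ is the stabilizer of $U_{n-1}$ in $\PGL_n(q)$. Each
element of $P$ is represented by a unique $g\in\GL_n(q)$ with
$gx_n\in x_n+U_{n-1}$.

For $u\in U_{n-1}$, let $\tau_u$ be the transvection that fixes $U_{n-1}$
pointwise and sends $x_n$ to $x_n+u$. It acts trivially on the residue field,
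so it lies in the inertia group $J$. For $g$ as above,
$$ g\,\tau_u\,g^{-1}=\tau_{gu}. $$
Thus an element of $P$ that centralizes $J$ fixes $U_{n-1}$ pointwise, and is
itself one of the $\tau_u$. The centralizer of $J$ in $P$ is therefore abelian.
By Proposition~\ref{prop:drop},
$$
   w(B_n/A_n)\geq w(\wt B_n/\wt A_n)+1\geq w(B_{n-1}/A_{n-1})+1,
$$
and the result follows by induction.
\end{proof}

\begin{proof}[Proof of the Theorem]
Let $\Scl$ be any class that omits $\PSL_2(q)$, for example the solvable
groups. Let $K=k(a_1,\ldots,a_{n-1})$, and let $L$ be the splitting field of
$f$. The polynomial $f$ is linear in $a_1$ with coprime coefficients, so it is
irreducible over $K$. Since $K_w$ is normal, it contains $L$ as soon as it
contains one root. We must show that $w(L/K)\geq n-1$.

Suppose first that $k$ has characteristic $p$. By Dickson's theorem \cite{Di},
$$
   \prod_{u\in U_n}(X-u)=X^{q^n}+c_{n-1}X^{q^{n-1}}+\cdots+c_1X^q+c_0X,
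$$
where $c_0,\ldots,c_{n-1}$ are algebraically independent and generate $A_n$.
Choose $\lambda$ with $\lambda^{q^n-1}=c_0$. The elements
$c_i\lambda^{q^i-q^n}$, for $1\leq i<n$, are algebraically independent, and we
identify them with the $a_i$. Then $K\subset A_n(\lambda)\subset(A_n)_0$.
Setting $X=\lambda Z$ turns the product above into
$$
   \lambda^{q^n}\bigl(Z^{q^n}+a_{n-1}Z^{q^{n-1}}+\cdots+a_1Z^q+Z\bigr)
   =\lambda^{q^n}Z\,f(Z^{q-1}).
$$
So each $(x_i/\lambda)^{q-1}$ is a root of $f$. If $L\subset K_w$, then every
$x_i$ lies in $(A_n)_w$, and Proposition~\ref{prop:GL} gives $w\geq n-1$.

Now suppose that $k$ has characteristic $0$. Extend the $p$-adic valuation of
$\Q$ to $k$, take its Gauss extension to $K$, and extend this to $L$. Then
$\wt K=\wt k(a_1,\ldots,a_{n-1})$. As $f$ is monic with integral coefficients,
its reduction splits in $\wt L$. The first case and
Corollary~\ref{cor:special} give $w(L/K)\geq w(\wt L/\wt K)\geq n-1$.
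\end{proof}

Since $\trdeg_kK=n-1$, we always have $L\subset K_{n-1}$. The proof therefore
gives

\begin{cor}\label{cor:exact}
Let $q\geq4$, $n\geq 2$ and $\PSL_2(q)\notin\Scl$. In characteristics $0$ and
$p$, the splitting field of (\ref{poly}) has weight exactly $n-1$. In
characteristic $p$, $w_k(\GL_n(q))=n-1$.
\end{cor}

\section{Example: $E_6$}
Proposition~\ref{prop:drop} also applies to groups that contain no
transvections. We only need a subgroup shaped like the stabilizer of a
hyperplane.

\begin{prop}\label{prop:local}
Let $k$ have characteristic $p$. Let $G$ be an admissible group with a subgroup
$Q=M\rtimes H$, where $M\neq1$ is an elementary abelian $p$-group on which $H$
acts faithfully. Then $w_k(G)\geq w_k(H)+1$.
\end{prop}

\begin{proof}
Let $M_k=M\otimes_{\F_p}k$ and $U=M_k\oplus kt$. Let $H$ act naturally on $M_k$
and fix $t$. Let $m\in M$ fix $M_k$ and send $t$ to $t+m$. This makes $U$ a
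faithful $Q$-module. The induced $G$-module is faithful, and equals $U\oplus Y$,
where $Y$ is the sum of the other translates of $U$. The stabilizer of $Y$ in
$G$ is $Q$.

By Hilbert's Theorem 90, $k(U)\otimes_kY$ has a basis $y_1,\ldots,y_s$ of
$Q$-invariants. Let $v_1$ be the lexicographic valuation of
$k(U\oplus Y)=k(U)(y_1,\ldots,y_s)$ that is trivial on $k(U)$ and positive on
the $y_i$. Let $v$ be its composite with the valuation $-\deg_t$ of the residue
field $k(U)$. The residue field of $v$ is $k(M_k)$, and $Q$ preserves $v$.

Conversely, suppose that $g\in G$ preserves the ring of $v$. The overrings of
this ring form a finite chain, so $g$ preserves the ring of $v_1$. It thus
preserves the center of $v_1$ on the symmetric algebra of $U\oplus Y$, which is
the ideal generated by $Y$. Hence $g\in Q$.

So the decomposition group is $Q$, and the inertia group is $M$, which is its
own centralizer in $Q$. The residue field of $k(U\oplus Y)^G$ lies in
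$k(M_k)^H$. Apply Proposition~\ref{prop:drop}.
\end{proof}

Lower bounds of this kind carry over to $\C$. Indeed, extend the $p$-adic
valuation to $\C$, and take the Gauss valuation in the standard basis of the
regular representation of $G$. Corollary~\ref{cor:special} gives
$w_\C(G)\geq w_{\wt\C}(G)$.

Now let $\Scl$ be the class of solvable groups, and let $G$ be the Weyl group of
type $E_6$. It has order $51{,}840$, trivial center, and a simple subgroup
$G'\simeq\SU_4(2)$ of index two, so it is admissible. It contains the Weyl
group of type $D_5$, which is $(\mathbb Z/2)^4\rtimes S_5$. Since $S_5$ is not
solvable, its weight is at least $1$. Proposition~\ref{prop:local} with $p=2$
gives
$$ w_k(G)\geq2\qquad\text{for } k=\C \text{ and for $k$ of characteristic } 2. $$
Thus radicals cannot reduce this form problem to one parameter, as they do for
the icosahedral group. A square root passes from $G$ to $G'$, so the same holds
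for every finite group that contains $G'$. Among the complex reflection groups,
these include $E_7$, $E_8$, $G_{33}$ and $G_{34}$.

\section{Congruence covers}
Equation (\ref{poly}) also arises by reduction from covers in complex geometry.
Let $p\geq5$ and $n\geq2$, and suppose that $\PSL_2(p)\notin\Scl$. Let
$\mathcal O$ be the ring of Witt vectors of $\overline\F_p$. Let $k$ be an
algebraic closure of its fraction field; as an abstract field, $k\simeq\C$.

We recall a result of J. Lubin and J. Tate \cite{LT}. The one-dimensional formal
group of height $n$ over $\overline\F_p$ has a universal deformation over
$R=\mathcal O[[u_1,\ldots,u_{n-1}]]$. Write multiplication by $p$ on it as
$\phi(X)=\sum_{j\geq1}b_jX^j$, and set $u_0=p$. Then $b_{p^n}$ is a unit, and
the $u_i$ may be chosen so that, for $0\leq i<n$,
$$
   b_{p^i}=u_i\qquad\text{and}\qquad
   b_j\in(u_0,\ldots,u_i)\ \text{ whenever } j<p^{i+1}.
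$$

\begin{cor}\label{cor:cover}
Let $\mathcal X$ be a smooth connected $\mathcal O$-scheme of relative dimension
$n-1$ carrying a $p$-divisible group $\mathcal G$. Suppose that the completion
of $(\mathcal X,\mathcal G)$ at some closed point is the universal deformation
above. Then the extension of the function field of $\mathcal X_k$ generated by
the $p$-torsion points of $\mathcal G$ has weight exactly $n-1$.
\end{cor}

\begin{proof}
The weight is at most $\dim\mathcal X_k=n-1$. The function field embeds in the
fraction field $K$ of $R\otimes_{\mathcal O}k$, so it suffices to prove the
lower bound over $K$. By Weierstrass preparation, the $p$-torsion points are the
roots of a monic polynomial $g=e\phi$ of degree $p^n$, where $e$ is a unit of
$R[[X]]$.

Choose $\lambda\in k$ with $\lambda^{p^n-1}=p$, and scale the valuation of $k$
so that $v(\lambda)=1$. Extend $v$ to $K$ by the Gauss rule
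$$
   v\Bigl(\sum_\alpha r_\alpha u^\alpha\Bigr)
   =\min_\alpha\Bigl(v(r_\alpha)+\sum_{i=1}^{n-1}\alpha_i\,(p^n-p^i)\Bigr).
$$
Then $\wt K=\overline\F_p(a_1,\ldots,a_{n-1})$, where the residues $a_i$ of
$u_i\lambda^{p^i-p^n}$ are algebraically independent. If $p^i\leq j<p^{i+1}$ and
$i<n$, then $v(b_j)\geq p^n-p^i$. Hence $v(b_j\lambda^j)\geq p^n$ for all $j$,
with equality only for $j=1,p,\ldots,p^n$. It follows that
$\lambda^{-p^n}g(\lambda Z)$ is monic with integral coefficients and reduces to
$$
   Z^{p^n}+\varepsilon\,\bigl(a_{n-1}Z^{p^{n-1}}+\cdots+a_1Z^p+Z\bigr),
$$
where $\varepsilon\in\overline\F_p^{\,*}$ is the residue of $e(0)$. After $Z$
and the $a_i$ are rescaled by constants, this is a constant multiple of
$Zf(Z^{p-1})$, with $q=p$. Apply Corollaries~\ref{cor:special}
and~\ref{cor:exact}.
\end{proof}

This reduction is closely related to T. Yoshida's description of the first
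level of the Lubin--Tate tower \cite{Yo}. The hypothesis of
Corollary~\ref{cor:cover} holds for the unitary Shimura varieties of M. Harris
and R. Taylor, at a place of good reduction with completion $\Q_p$: their
special fibers have supersingular points, and the completion at such a point is
the universal deformation (\cite{HT}, Section III.4). Over $\C$, the components
of these varieties are compact quotients of the ball of dimension $n-1$. So for
a component through a supersingular point, radicals cannot reduce the
congruence cover at that place to fewer than $n-1$ parameters.

\section{Hermitian forms}
We now turn to upper bounds. In this section, $\Scl$ is the class of solvable
groups. Let $k$ have characteristic $p$, and let $q$ be a power of $p$. A
{\em $q$-form} on $V=k^N$ is a nonzero pairing
$h(x,y)=\sum h_{ij}\,x_i\,y_j^q$. Hermitian forms over $\F_{q^2}$ are examples,
and they appear in this context in \cite{ER}. The next proof finds a zero of
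$h(x,x)$ by radicals, using Brauer's method of diagonalization \cite{Br45}.

\begin{prop}\label{prop:herm}
Let $N=3$ or $4$. Let $\widehat G\subset\GL(V)$ be a finite irreducible group
that preserves a $q$-form $h$. If its image $G$ in $\PGL(V)$ is nonabelian and
simple, then $w_k(G)\leq N-2$. In fact, radicals and a single algebraic function
of $N-2$ variables solve the form problem of $G$.
\end{prop}

\begin{proof}
Let $L/K$ be a form problem of $G$, and let $E=K_0$. The restriction map
$\rho:\Gamma_E\to G$ is onto. Let $\mu$ be the group of scalars in
$\widehat G$. The obstruction to lifting $\rho$ to $\widehat G$ lies in
$H^2(\Gamma_E,\mu)\subset\Br(E)$, and it is the class of a central simple
algebra of degree $N$. This algebra splits over an extension of degree at most
$4$, and $E$ has no proper extension of such degree. So $\rho$ has a lift
$\widehat\rho$.

Let $\sigma\in\Gamma_E$ act on $V\otimes_k\Omega$ by
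$\widehat\rho(\sigma)\otimes\sigma$. The invariants form an $E$-space $V'$ of
dimension $N$, on which $h$ takes values in $E$. Choose a nonzero $a\in V'$.
Since $E$ is perfect, the conditions $h(a,b)=0$ and $h(b,a)=0$ each define a
linear subspace of codimension at most one. As $N\geq3$, some nonzero $b\in V'$
satisfies both. Then
$$ h(a+tb,\,a+tb)=h(a,a)+t^{q+1}h(b,b). $$
If $h(a,a)$ and $h(b,b)$ are nonzero, then $a$ and $b$ are independent, and a
radical $t\in E$ makes this expression vanish. In every case, $V'$ contains a
nonzero $x$ with $h(x,x)=0$.

The point $[x]$ lies on a hypersurface of $\PP(V)$ defined over $k$. So the
ratios of its coordinates generate a field $F'$ with $\trdeg_kF'\leq N-2$.
Applying $\sigma\in\Gamma_E$ to the coordinates moves $[x]$ to
$\rho(\sigma)^{-1}[x]$. Hence $\Gamma_E$ acts on $F'$ through $G$, and $F'$ is
algebraic over $F=F'\cap E$. The normal subgroup
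$\rho(\Gamma_{E\overline F})$ of $G$ therefore fixes $[x]$. By irreducibility it
is not $G$, so it is trivial. Thus $L\subset E\overline F\subset K_{N-2}$.
\end{proof}

\begin{cor}\label{cor:hilbert}
Let $k$ have characteristic $p>7$.
\begin{enumerate}
\item[(a)] If $p\equiv11$ or $14\pmod{15}$, then the general sextic is solvable
by radicals and one algebraic function of one variable.
\item[(b)] If $p\equiv3$, $5$ or $6\pmod 7$, then the general septic is
solvable by radicals and one algebraic function of two variables.
\end{enumerate}
\end{cor}

\begin{proof}
After a square root is adjoined, these equations are form problems of the
alternating groups of degrees $6$ and $7$. Valentiner's triple cover of the
first group has an irreducible character of degree $3$ whose values generate
$\Q(\sqrt{-3},\sqrt5)$. The double cover of the second has one of degree $4$
whose values generate $\Q(\sqrt{-7})$ (see \cite{At}). The congruences say that
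the Frobenius element at $p$ acts on these fields as complex conjugation. Since
$p$ does not divide the order of the group, the representation reduces to an
irreducible module $V$ over $k$. The Frobenius twist of $V$ has the same Brauer
character as $V^*$, so the two are isomorphic. Such an isomorphism is an
invariant $p$-form in the sense above, and Proposition~\ref{prop:herm} applies.
\end{proof}

Hilbert conjectured that the sextic and the septic have resolvent degrees $2$
and $3$ over $\C$. By Corollary~\ref{cor:hilbert}, the analogous statements fail
for sets of primes of densities at least $1/4$ and $1/2$; the examples of
\cite{ER} are in a few small characteristics. Proposition~\ref{prop:herm} also
applies to $\SU_4(2)$. Together with Section 5, it shows that the Weyl group of
type $E_6$ has weight exactly $2$ in characteristic $2$.

\section{Remarks}
For $q=2$ or $3$, the group $\PSL_2(q)$ is solvable. If
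$\PSL_3(q)\notin\Scl$, the induction in Proposition~\ref{prop:GL} starts at
$n=3$ instead, and shows that (\ref{poly}) has weight at least $n-2$. More
generally, if $\PSL_m(q)\notin\Scl$ for some $m\leq n$, the same induction gives
weight at least $n-m+1$.

Our method bounds the sum of the numbers of variables along a chain of nested
functions. Hilbert's problem concerns their maximum. It remains unknown whether
any equation has resolvent degree greater than $1$ \cite{RS}. For (\ref{poly})
with $q\geq4$, we have shown that a solution by functions of one variable, if
there is one, must nest at least $n-1$ functions that are not radicals.

\end{document}
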